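\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Coh}{Coh}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\Knum}{\mathrm{K_{num}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
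\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sh}{\mathsf h}
\newcommand{\bn}{{\boldsymbol\nu}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}

\title[Stability conditions on the orthogonal of the structure sheaf]{Stability conditions and moduli spaces on\\ the orthogonal of the structure sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every complex Fano manifold $X$, we construct stability conditions with full support and proper moduli spaces on the semiorthogonal component $\cO_X^\perp\subset\Db(X)$. This follows from a result on arbitrary simply connected projective manifolds: the distinguished component of the stability manifold has a boundary point at which $\cO_X$ is the only massless stable object.
\end{abstract}

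\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bridgeland stability conditions are now known to exist on every projective scheme \cite{Li26,LLL}. Semiorthogonal components of derived categories, on the other hand, have so far been treated one family of varieties at a time. The aim of this article is to extend the existence theorem, together with its conclusion on moduli spaces, to a component which is present on all Fano manifolds.

\subsection{Main result}
Let $X$ be a smooth projective complex variety. By \cite[Theorems 1.1 and 1.3]{LLL}, the space of stability conditions on $\Db(X)$ has a nonempty distinguished component, whose members have proper good moduli spaces. They also have a \emph{mass-Hom bound} \cite{HLR}: for each object $G$, the dimension of $\Hom(G,E)$ is at most a constant times the mass of $E$. Cheng \cite{Cheng} deduced the support property for the whole numerical Grothendieck group. We write $\Stab^\dagger(X)$ for the resulting component of the space $\Stab(X)$ of stability conditions with full support.

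The problem of constructing stability conditions on semiorthogonal components is raised in \cite[Section 1.7]{LLL}. If $\cO_X$ is exceptional, then
\[
\Db(X)=\langle\cO_X^\perp,\cO_X\rangle,\qquad \cO_X^\perp=\{E\mid H^\bullet(X,E)=0\}.
\]

\begin{theorem}\label{thm:main}
Let $X$ be a simply connected smooth projective complex variety of dimension at least $2$ with $H^{>0}(X,\cO_X)=0$, for instance a Fano or rationally connected one. Then $\cO_X^\perp$ admits a stability condition with a mass-Hom bound which satisfies the support property for $\Knum(\cO_X^\perp)$. Throughout its connected component, the semistable objects of given class and phase admit a proper good moduli space.
\end{theorem}

Earlier constructions cover the Kuznetsov components of Fano threefolds of Picard rank one and of cubic fourfolds \cite{BLMS}, of Gushel--Mukai varieties \cite{PPZ}, and most recently of all Fano hypersurfaces \cite{ATL}. These components are often smaller than $\cO_X^\perp$, but the proofs depend on the dimension or on the equations of $X$. General criteria for inducing bounded t-structures are given in \cite{KLP}. Theorem~\ref{thm:main} places no upper bound on the dimension or the Picard rank, and it uses no description of $X$.

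\subsection{Conifold points}
We obtain Theorem~\ref{thm:main} by showing that the distinguished component reaches a boundary point of the kind which, for Calabi--Yau manifolds, is called a conifold point. Here $\cO_X$ need not be exceptional.

\begin{theorem}\label{thm:conifold}
Let $X$ be a simply connected smooth projective complex variety of dimension $n\geq2$. There is a path $(\tau_t)_{0<t\leq1}$ in $\Stab^\dagger(X)$, with constant heart $\cA$ and central charges $Z_t=(1-t)Z_0+tZ_1$, such that $\tau_1$ is geometric and the following hold.
\begin{enumerate}[\rm(1)]
\item The sheaf $\cO_X$ is $\tau_t$-stable for all $t$, and $Z_0(\cO_X)=0$.
\item There is a constant $C$, independent of $t$, such that $\|[E]\|\leq C|Z_t(E)|$ for every $\tau_t$-stable object $E$ which is not a shift of $\cO_X$.
\item The pair $(Z_0,\cA)$ induces a stability condition on $\Db(X)/\langle\cO_X\rangle$ with respect to $\Knum(X)/\ZZ[\cO_X]$.
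\end{enumerate}
\end{theorem}

For the general theory of boundary points with massless objects, see \cite{Bol,BPPW,Chou}.

\begin{remark}
Some hypothesis on $\pi_1(X)$ is necessary in Theorem~\ref{thm:conifold}. A torsion line bundle acts trivially on central charges and fixes a point of $\Stab^\dagger(X)$, by \cite[Lemma 6.7]{LLL}. It therefore fixes the whole component, and becomes massless together with $\cO_X$.
\end{remark}

\subsection{Outline of the proof of the main theorem}
We look for a stability condition and a linear form $\rho$ which vanishes on $\cO_X$ and is uniformly positive on the other stable objects of nearby phase. On a surface the candidate is $-\ch_2$. Its positivity rests on the fact that a stable bundle with small curvature per unit of rank has a section, provided that $\pi_1=1$ (Section~\ref{sec:flat}).

In higher dimension, let $T$ denote the twist by $\cO_X(1)$. Starting from a central charge $Z$ of \cite{LLL}, we construct in Section~\ref{sec:interpolation} stability conditions with central charges
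\[
(1-\nu_1T)\cdots(1-\nu_{n-2}T)Z.
\]
As the $\nu_j$ tend to $1$, they degenerate to tilt-stability (Section~\ref{sec:tilt}), for which the Bogomolov inequality is sharp at $\cO_X$. It remains to lift sections from a surface to $X$. Hyperplane sections do not give the required vanishing, so we use general determinantal hypersurfaces of large degree (Section~\ref{sec:restriction}). The form $\rho$ is constructed in Section~\ref{sec:isolation}, and the theorems are deduced in Section~\ref{sec:proof}.

\subsection{Open questions}
Our method removes a single line bundle. For a Fano manifold of index $k\geq2$, it does not treat $\langle\cO_X,\dots,\cO_X(k-1)\rangle^\perp$. Arbitrary exceptional collections of line bundles cannot be allowed, in view of Krah's phantom \cite{Krah}. We also work over $\CC$ rather than over a general base: we do not know whether the constants in Proposition~\ref{prop:surface} stay bounded as a variety degenerates.

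\subsection{Conventions}
We fix $X\subset\PP^N$ as in Theorem~\ref{thm:conifold}, with hyperplane class $H$, and put $p=n-2$ and $V=H^0(\PP^N,\cO(1))$. We write
\[
r=H^n\ch_0,\qquad d=H^{n-1}\ch_1,\qquad e=H^{n-2}\ch_2,\qquad \mu=d/r.
\]
Functors are derived. Unless otherwise specified, $c$ and $C$ are positive constants which may change from line to line.

\section{Masses and deformations}

This section fixes notation and proves a Schwarz lemma for families of stability conditions.

\subsection{Mass measures}
Let $\sigma=(Z,\cP)\in\Stab(X)$. The \emph{mass measure} $\fm_\sigma(E)$ is the measure on $\RR$ which places the weight $|Z(A)|$ at the phase of each HN factor $A$ of $E$; compare \cite{HLR2}. Its total weight is the mass $m_\sigma(E)$. For $\phi\in\RR$, put
\begin{gather*}
\theta_{\sigma,\phi}=\Im(e^{-i\pi\phi}Z),\qquad
\ell_{\sigma,\phi}(E)=\int_\phi^{\phi+1}\sin\pi(x-\phi)\,d\fm_\sigma(E)(x),\\
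R_{\sigma,\phi}=\sum_{i\in\ZZ}\ell_{\sigma,\phi+i}.
\end{gather*}
Then $\theta_\phi=\sum_i(-1)^i\ell_{\phi+i}$. The number $\ell_\phi(E)$ is the value of $\theta_\phi$ on the zeroth cohomology of $E$ in the heart $\cP((\phi,\phi+1])$. Hence $\ell_\phi$, $R_\phi$ and $m=\frac\pi2\int\ell_\phi\,d\phi$ are subadditive on exact triangles.

A compactly supported measure is determined by the integrals $\ell_\phi$. It is supported in $[x,y]$ if and only if they vanish for $\phi\geq y$ and for $\phi\leq x-1$. Thus bounds on the support pass to extensions, also for weak limits of mass measures.

We write $\sigma\leq\tau$ if $\phi^\pm_\sigma(E)\leq\phi^\pm_\tau(E)$ for all $E\neq0$; this is the opposite of the order of \cite{Li25,LLL}. We denote by $\sigma+x$ the rotation of $\sigma$ which adds $x$ to all phases, and by $\dist$ the distance between slicings. For a line bundle $M$, the stability condition $T_M\sigma$ assigns to $E$ the phases and the central charge of $E\otimes M$, and $T=T_{\cO(1)}$. The dual $\sigma^\vee$ has slices $\cP(-\phi)^\vee$ and central charge $E\mapsto\overline{Z(E^\vee)}$.

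\subsection{Variation of phases}
For a linear form $W$, let $\|W\|_\sigma$ be the supremum of $|W/Z|$ on semistable objects. If it is small, then $Z+W$ is the central charge of a deformation of $\sigma$ at distance $O(\|W\|_\sigma)$ \cite[Theorem 7.1]{Bri07}. Suppose next that a quadratic form $Q$ gives the support property for $\sigma$, and is negative definite on the kernels of a path of central charges starting at $Z$. Then the path lifts, and $Q$ remains nonnegative on semistable objects \cite[Theorem 1.2]{Bay19}. We also use that stability of an object is an open condition, and that any two mass functions in one connected component are comparable.

\begin{lemma}\label{lem:variation}
Let $\sigma_t$ be a smooth path. If $\Im(\dot Z_t/Z_t)\geq0$ on $\sigma_t$-stable objects for all $t$, then $\sigma_t$ is nondecreasing. In general, the speed of $\sigma_t$ for $\dist$ is at most $\sup_t\|\dot Z_t\|_{\sigma_t}/\pi$. In a holomorphic family, $\phi^+(E)$ and $-\phi^-(E)$ are subharmonic.
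\end{lemma}

\begin{proof}
At a given parameter, let $A$ be a stable subobject of the first HN factor of $E$. At nearby parameters $A$ is stable, and so
\begin{equation}\label{eq:support}
\phi^+(E)\geq\phi(A),\quad\text{with equality at the given parameter.}
\end{equation}
As $\pi\phi(A)=\Im\log Z(A)$, this bounds the right Dini derivatives of $\phi^+(E)$ from below and gives the sub-mean value property. The argument for $\phi^-$ is symmetric.
\end{proof}

\begin{lemma}\label{lem:schwarz}
For every $B$ there is a constant $C$ with the following property. If $\sigma_z$ is holomorphic near the disc $|z|\leq s$ and $\dist(\sigma_z,\sigma_{z'})\leq B$ there, then $\|Z'_0\|_{\sigma_0}\leq C/s$.
\end{lemma}

\begin{proof}
We use Brody's rescaling argument. The function $f(z)=\|Z_z'\|_{\sigma_z}$ is bounded on the disc. Choose $z_0$ where $(s-|z|)f(z)$ is at least half its supremum, and use the coordinate $f(z_0)(z-z_0)$. We get a family on a disc of radius $sf(0)/4$ for which the new function $f$ is at most $4$, and equals $1$ at the origin.

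If the lemma fails, we find such families on discs of radii tending to infinity. In the $k$-th family choose $E_k$ semistable at the origin, with $|Z_0'(E_k)/Z_0(E_k)|\geq\frac12$. By Lemma~\ref{lem:variation}, the functions $\pm(\phi_z^\pm(E_k)-\phi_0(E_k))$ are subharmonic, uniformly Lipschitz and bounded by $B$. A bounded subharmonic function on $\CC$ is constant, so they tend to $0$ locally uniformly. Hence the harmonic functions $\arg(Z_z(E_k)/Z_0(E_k))$ tend to $0$ on the unit disc, and so do their gradients at the origin. This is a contradiction.
\end{proof}

\section{Interpolation of stability conditions}\label{sec:interpolation}

In this section we lift the operators $1-\nu T$ to stability conditions. The comparison of a stability condition with its twists, on which this relies, comes from \cite{Li25}.

\subsection{Tame stability conditions}
We call $\sigma$ \emph{tame} if $\dist(\sigma,T\sigma)<1$. This condition is open and is preserved by duality. We need four properties of a tame $\sigma$.
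\begin{enumerate}[\rm(T1)]
\item We have $\sigma\leq T\sigma$, and tameness already follows from $T\sigma\leq\sigma+c$ with $c<1$. All skyscraper sheaves are stable of the same phase. Among tame stability conditions, this phase and $Z$ determine $\sigma$. See \cite[Propositions 3.26, 3.27, 11.4 and Lemma 6.7]{LLL}.
\item Suppose that points have phase $n$. Then every $Q\in\cP(<1)$ is a complex of vector bundles in degrees $\geq0$, and a sheaf of dimension $k$ lies in $\cP([n-k,n])$.
\item Tensoring with $\Omega_{\PP^N}(2)$ preserves $\cP(>\phi)$.
\item If a line bundle $M$ is generated by $k$ sections and $\dist(\sigma,T_M\sigma)\leq\frac1{4k}$, then $m(E\otimes M^{\pm1})\leq2k\,m(E)$ for all $E$.
\end{enumerate}
Property (T2) only uses the semistability of points, as in \cite[Lemma 10.1]{Bri08}. Indeed, Serre duality gives $\Hom(Q,\cO_x[j])=0$ for $j\geq1$; a sheaf of dimension $k$ has no $\mathrm{Ext}^{<n-k}$ to a vector bundle; and objects of $\cP(>n)$ lie in negative degrees. In particular, two such slicings are at a distance bounded in terms of $n$. For (T3), the Koszul complex writes $\Omega_{\PP^N}(2)$ as an extension of objects $\cO(-i)[i]$ with $i\geq0$. For (T4), take $E\in\cP(\phi)$ and apply $\ell_{\phi-1/2}$ to the Koszul complex of the $k$ sections.

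\begin{lemma}\label{lem:avoid}
Let $\sigma_k$ be a sequence with $\dist(\sigma_k,T\sigma_k)\leq c<1$ and $m_{\sigma_k}(F(\pm1))\leq Cm_{\sigma_k}(F)$ for all $k$ and $F$. Let $E_k$ be $\sigma_k$-semistable and put $\lambda_k(l)=Z_k(E_k(l))/Z_k(E_k)$. If $\Im\lambda_k(1)\to0$, then $\lambda_k(l)\to1$ for all $l\in\ZZ$.
\end{lemma}

By the support property, the hypothesis on $\sigma_k$ holds for a constant tame sequence.

\begin{proof}
Normalize so that $E_k$ has phase $0$ and mass $1$. We may assume that $\lambda_k$ converges to a polynomial $\lambda$. Call $l$ good if the limits of $\fm(E_k(l))$ are supported at $0$. If $l$ is good, the limits for $l\pm1$ are supported in $\pm[0,c]$. So $l\pm1$ is then good if and only if $\lambda(l\pm1)$ is real. In particular $0$ and $1$ are good.

If $l-1$ and $l$ are good, the Euler sequence and (T3) give
\[
\ell_0(E_k(l+1))\leq(N+1)\ell_0(E_k(l))+\ell_0\bigl(E_k(l-1)\otimes\Omega_{\PP^N}(2)[1]\bigr)\longrightarrow0.
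\]
Thus all $l\geq0$ are good. Hence $\lambda$ is real, and all $l\in\ZZ$ are good. Applying $\ell_{-1/2}$ to the Koszul complex of the $l$-th powers of the coordinates, we get $0\leq\lambda(l)\leq N+1$ for all $l>0$. So $\lambda$ is constant.
\end{proof}

\subsection{The operators $1-\nu T$}

\begin{proposition}\label{prop:flow}
Let $\sigma$ be tame and let $\nu\geq0$, $\nu\neq1$. There is a unique tame $\sigma_\nu$ with central charge $Z-\nu TZ$ such that
\begin{equation}\label{eq:sandwich}
T\sigma-1\leq\sigma_\nu\leq\sigma.
\end{equation}
It depends continuously on $(\sigma,\nu)$, and is nonincreasing in $\nu\in[0,1)$. These operations commute. Up to a positive scalar, for $\nu>0$ we have
\begin{equation}\label{eq:dual}
(\sigma^\vee)_{1/\nu}=T\bigl((\sigma_\nu)^\vee\bigr)-1.
\end{equation}
\end{proposition}

\begin{proof}
Once existence is known, uniqueness, continuity and commutation follow from (T1). The operation \eqref{eq:dual} preserves the defining conditions, so we may assume $\nu<1$.

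The closure of the set of values of $TZ/Z$ on semistable objects is a compact subset of the closed upper half-plane. By Lemma~\ref{lem:avoid}, it meets $\RR$ only at $1$. Choose $u>1$ with $u\nu<1$ and put $Q_1=\Im(\overline Z\cdot TZ)$. For some $\eta>0$ and all large $L$, the form
\[
u^2|Z|^2-|TZ|^2+LQ_1-\eta\|\cdot\|^2
\]
is nonnegative on $\sigma$-semistable objects. It is negative definite on $\ker(Z-tTZ)$ for $0\leq t\leq\nu$. So this path lifts to a path $\sigma_t$. Letting $L\to\infty$, we see that $Q_1\geq0$ on $\sigma_t$-semistable objects. By Lemma~\ref{lem:variation}, $\sigma_t$ is nonincreasing.

We claim that $\dist(\sigma_t,T\sigma)<1$. Otherwise this distance equals $1$ for some $t$. Then there are $E_k\in\cP_t(\phi_k)$ whose first HN factors $P_k$ for $T\sigma$ have phases $\psi_k$ with $\psi_k-\phi_k\to1$. Since $\sigma_t\leq T\sigma$, the object $(E_k/P_k)[-1]$ lies in $\cP_t(\leq\phi_k)$. Hence $P_k\in\cP_t([\psi_k-1,\phi_k])$. It follows that the bounded sequence $Z(P_k)/Z(P_k(1))$ has a real limit point which is at most $t$. As $P_k(1)$ is $\sigma$-semistable, this contradicts Lemma~\ref{lem:avoid} for $\sigma^\vee$.

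The claim gives \eqref{eq:sandwich}. It also gives $T\sigma_\nu\leq T\sigma\leq\sigma_\nu+c$ with $c<1$, so $\sigma_\nu$ is tame.
\end{proof}

For $I\subset\ZZ$, write $\ell^I_\phi=\sum_{i\in I}\ell_{\phi+i}$.

\begin{lemma}\label{lem:convex}
The function $\nu\mapsto\ell_{\sigma_\nu,\phi}(E)$ is the restriction of a convex function on $[0,\infty)$. If $\nu'<\nu<\nu''<1$ and $\nu''=\nu+\lambda(\nu-\nu')$, then
\[
\ell^I_{\sigma_{\nu''},\phi}\leq(1+\lambda)\ell^I_{\sigma_\nu,\phi}+\lambda R_{\sigma_{\nu'},\phi}.
\]
\end{lemma}

\begin{proof}
Write $\theta_\nu=\theta_{\sigma_\nu,\phi}$ and $\cA=\cP((\phi,\phi+1])$. By \eqref{eq:sandwich}, the corresponding heart of $\sigma_\nu$ is a tilt of $\cA$. The value of $\theta_\nu$ on the torsion part of $F\in\cA$ is $g_\nu(F)=\max_{J\subset F}\theta_\nu(J)$. So
\[
\ell_{\sigma_\nu,\phi}(E)=g_\nu(H^0_\cA E)+g_\nu(H^{-1}_\cA E)-\theta_\nu(H^{-1}_\cA E),
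\]
which is convex in $\nu$.

The aisles for $\nu',\nu,\nu''$ and all their shifts form a chain. So $E$ has a filtration which refines the three cohomology filtrations, and it suffices to treat one factor $A$. We have $\theta_{\nu''}=(1+\lambda)\theta_\nu-\lambda\theta_{\nu'}$. If $A$ lies in the same degree for $\nu$ and $\nu''$, we use the triangle inequality. Otherwise $\theta_\nu(A)\theta_{\nu''}(A)\leq0$, and hence $|\theta_{\nu''}(A)|\leq\lambda|\theta_{\nu'}(A)|$.
\end{proof}

For $\bn=(\nu_1,\dots,\nu_p)$, let $\sigma_\bn=(Z_\bn,\cP_\bn)$ be the result of applying the $p$ operations to $\sigma$. The function $\ell_{\bn,\phi}(E)$ is nonnegative and convex in each $\nu_j$, so it is Lipschitz near $(1,\dots,1)$. Therefore the weak limit
\[
\fm_*(E)=\lim_{\bn\to(1,\dots,1)}\fm_\bn(E)
\]
exists, and each $\nu_j$ may approach $1$ from either side. We define $m_*$, $\ell_{*,\phi}$, $R_{*,\phi}$ and $\theta_{*,\phi}$ from $\fm_*$ and $Z_*=(1-T)^pZ$. The first three are subadditive.

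\subsection{The starting point}
Put $w=1/(100N)$.

\begin{proposition}\label{prop:start}
There is a tame $\sigma\in\Stab^\dagger(X)$ for which points have phase $n$, with central charge $Z=(-1)^n\int_Xe^{-(b+ia)H}\gamma\ch$ for rational $a,b,\gamma$, such that:
\begin{enumerate}[\rm(1)]
\item $\dist(\sigma_\bn,T\sigma_\bn)\leq w$ for all $\bn\in[0,1)^p$;
\item $\phi^+_\sigma(\cO_X)\leq\frac12$, and there is $j_0\geq1$ with $\phi^-_\sigma(\cO_X(j))\geq n-\frac1{10}$ for $j\geq j_0$;
\item for some $\alpha>1$ and some rational $\beta>0$,
\[
Z_*=e-\beta d+\tfrac12(\beta^2-\alpha^2)r+ia(\beta r-d).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $z=b+ia$ with $a\gg0$, let $\tilde\sigma^z$ be the geometric stability condition of \cite[Theorem 6.2]{LLL}, rotated so that points have phase $n$. It has full support by \cite[Corollary B]{Cheng}. Its central charge $\tilde Z$ has the stated form, with the class $\mathrm{td}_X/\mathrm{td}_{\PP^N}$ in place of $\gamma$. The family is holomorphic and $T\tilde\sigma^z=\tilde\sigma^{z-1}$. By (T2) and Lemma~\ref{lem:schwarz}, $\dist(\tilde\sigma^z,T\tilde\sigma^z)=O(1/a)$.

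Choose $k,k'$ such that $M=\omega_X(k)$ and $M^{-1}(k')$ are globally generated. For $a\gg0$, tensoring with these bundles does not lower phases \cite[proof of Theorem 7.8]{LLL}. Hence $\dist(\tilde\sigma^z,T_M\tilde\sigma^z)=O(1/a)$. For semistable $E$, property (T4) shows that $l\mapsto\tilde Z(E\otimes M^l)/\tilde Z(E)$ is uniformly bounded on the integers $0\leq l\leq ca$. As it is a polynomial of degree at most $n$, we get $\|T_M\tilde Z-\tilde Z\|_{\tilde\sigma^z}=O(1/a)$.

On a half-plane $a>a_1$ we thus obtain a holomorphic family of tame stability conditions $\sigma^z$, at distance $O(1/a)$ from $\tilde\sigma^z$, with central charges $\frac12(\tilde Z+T_M\tilde Z)$. The new class $\gamma$ has $\gamma_1\in\QQ H$. This gives (3) for $a,b\gg0$, with $\beta-b$ and $\alpha^2-a^2$ constant. By (T1), $T\sigma^z_\bn=\sigma^{z-1}_\bn$. So Lemma~\ref{lem:schwarz}, applied to $z\mapsto\sigma^z_\bn$, gives (1) for $a\gg0$.

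Finally, $\tilde\sigma^z$ is pulled back from $\PP^N$. There $\cO(j)$ is semistable, of phase $n-N+\frac N\pi\arg(z-j)$ in our normalization; see \cite[Section 4.2]{LLL}. The sheaf $\cO_X$ is represented by a bounded complex of sums of line bundles on $\PP^N$ in degrees $\leq0$. By duality, it is also represented by one in degrees $\geq n-N$. This gives (2) when $b\gg a\gg0$.
\end{proof}

From now on $\sigma$, $\sigma_\bn$ and $\fm_*$ refer to this choice. For $\bn\in[0,1)^p$ we have $\sigma_\bn\in\Stab^\dagger(X)$, so $\sigma_\bn$ has a mass-Hom bound. By (T4), twisting by $\cO(\pm1)$ changes $m_\bn$ at most by a factor independent of $\bn$.

\section{Restriction to determinantal subvarieties}\label{sec:restriction}

We show that tensoring with a general matrix of linear forms turns $\sigma_\nu$-semistable objects into almost $\sigma$-semistable ones.

\subsection{Ranks of large matrices}
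For vector spaces, the following min-max formula goes back to \cite{CB,FR}. The proof uses Wong sequences, as in \cite{IQS}.

\begin{lemma}\label{lem:rank}
Let $\cA$ be a $\CC$-linear abelian category with an additive function $\theta\geq0$ taking values in a discrete subgroup of $\RR$. Let $V\to\Hom(A,B)$ be a linear map and let $\nu\in\QQ_{>0}$. Then
\[
\inf_\varphi\frac{\theta(\ker\varphi)}D=\max_{A'\subset A}\bigl(\theta(A')-\nu\theta(VA')\bigr),
\]
where $\varphi\colon A^D\to B^{\nu D}$ runs over matrices of all sizes with entries in $V$. Finitely many such infima can be approximated by a single matrix.
\end{lemma}

\begin{proof}
Replacing $A,B$ by powers and $V$ by a space of matrices, we may assume $\nu=1$. Let $\kappa$ and $\kappa_0$ be the two sides. Clearly $\kappa\geq\kappa_0$; suppose that $\kappa>\kappa_0$. With $V$ acting diagonally, induction on $D$ gives $\theta(A')-\theta(VA')\leq\kappa_0D$ for all $A'\subset A^D$.

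Given $\varphi$, put $A_1=\ker\varphi$ and $A_{i+1}=\varphi^{-1}(VA_i)$. Let $d_i$ be the value of $\theta$ on the image of $VA_i$ in $\operatorname{coker}\varphi$. Then
\[
\theta(A_{i+1})=\theta(\ker\varphi)+\theta(VA_i)-d_i\geq\theta(A_i)+(\kappa-\kappa_0)D-d_i.
\]
So $d_i\geq(\kappa-\kappa_0)D/2$ for some $i$ bounded independently of $\varphi$.

Define matrices $\Phi_i$ of size $n_iD$, where $n_1=1$ and $n_{i+1}=1+n_i\dim V$, by $\Phi_1=\varphi$ and
\[
\Phi_{i+1}\bigl(x,(y_s)_s\bigr)=\Bigl(\varphi x-\sum_ss\operatorname{pr}(y_s),\ (\Phi_iy_s)_s\Bigr).
\]
Here $s$ runs over a basis of $V$, and $\operatorname{pr}$ is the projection to the first copy of $A^D$. Inductively, $\operatorname{pr}(\ker\Phi_i)=A_i$ and
\[
\theta(\ker\Phi_{i+1})=\theta(\ker\varphi)+\dim V\cdot\theta(\ker\Phi_i)-d_i\leq n_{i+1}\theta(\ker\varphi)-d_i.
\]
Thus $\theta(\ker\varphi)/D$ can always be lowered by a fixed amount, which is absurd. For the last assertion, apply the formula in a product of categories.
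\end{proof}

\subsection{The restriction theorem}
A \emph{$\nu$-complex} of size $D$ is a complex $U=[\cO_X^D\to\cO_X(1)^{\nu D}]$ in degrees $0$ and $1$, given by a matrix with entries in $V$.

\begin{proposition}\label{prop:restriction}
Let $\tau$ be tame and let $\nu\neq1$ be a positive rational number.
\begin{enumerate}[\rm(1)]
\item For every $\nu$-complex $U$, we have $D\,\ell_{\tau_\nu,\phi}(G)\leq\ell_{\tau,\phi}(G\otimes U)$.
\item Suppose that the central charge of $\tau$ takes values in $\QQ(i)$ and that $\dist(\tau_\nu,T\tau_\nu)\leq w$. Let $G\in\cP_{\tau_\nu}([x,y])$ and $\eta>0$. Then there is a $\nu$-complex $U$ such that $\fm_\tau(G\otimes U)$ has weight at most $\eta D$ outside $[x-2w,y+2w]$. One $U$ can be chosen for finitely many $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\theta=\theta_{\tau,\phi}$, and let $H^i$ denote cohomology in $\cA=\cP_\tau((\phi,\phi+1])$.

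(1) If $F\in\cP_{\tau_\nu}((\phi,\phi+1])$, then by \eqref{eq:sandwich} the object $F\otimes U$ has cohomology in degrees $-1,0,1$ only. Hence $\theta(H^0(F\otimes U))\geq\theta(F\otimes U)=D\theta_{\tau_\nu,\phi}(F)$. If $F$ is the zeroth cohomology of $G$ for $\tau_\nu$, the same bound on the degrees shows that $H^0(F\otimes U)$ is a subquotient of $H^0(G\otimes U)$.

(2) Let $\phi\geq y+w$ be such that $\theta$ has discrete image; such $\phi$ are dense. We show that $\inf_U\ell_{\tau,\phi}(G\otimes U)/D=0$. This gives the upper bound, and \eqref{eq:dual} then gives the lower bound. Only finitely many values of $\phi$ are needed, so Lemma~\ref{lem:rank} provides a single $U$.

We have $G(1)\in\cP_{\tau_\nu}(\leq\phi)$, and hence $G(l)\in\cP_\tau(\leq\phi+1)$ for $l\leq2$. Put $M_l=H^0(G(l))$. Then $H^0(G\otimes U)=\ker(M_0^D\to M_1^{\nu D})$. We claim that
\begin{equation}\label{eq:expand}
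\theta\bigl(H^0(J(-1))\bigr)\leq\nu\theta(J)\qquad\text{for }J\subset M_l,\ l\leq2.
\end{equation}
Indeed, the fiber of $J(-1)\to G(l-1)$ lies in $\cP_\tau(\leq\phi)$. So \eqref{eq:sandwich} gives $J(-1)\in\cP_{\tau_\nu}((\phi-1,\phi])$, and therefore $\theta(J(-1))\leq\nu\theta(J)$. Since $\cA(1)$ is a tilt of $\cA$, the object $H^0(J(-1))(1)$ is a subobject of $J$. Applying the last inequality to it proves \eqref{eq:expand}.

Suppose that the infimum is positive. By Lemma~\ref{lem:rank}, there is a rational $\nu'>\nu$ such that $\theta(A)-\nu'\theta(VA)$ has a positive maximum over $A\subset M_0$. Let $A$ attain it, and put $B=VA\subset M_1$. The same lemma gives matrices $A^D\to B^{\nu'D}$ whose cokernels $Q_D$ satisfy $\theta(Q_D)/D\to0$.

The phases of $Q_D$ are at least $\phi^-(B)>\phi$. Twisting does not lower phases, and it changes masses by a bounded factor. Applying this to each HN factor gives $\theta(H^0(Q_D(1)))\leq C\theta(Q_D)$. Now let $J'\subset M_1$ and $J\subset M_2$ be the images of $H^0(A(1))$ and $H^0(B(1))$. Then $VJ'\subset J$. The functor $F\mapsto H^0(F(1))$ is right exact on $\cA$, so the cokernel of $J'^D\to J^{\nu'D}$ is a quotient of $H^0(Q_D(1))$. Hence
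\[
\theta(J')\geq\nu'\theta(J).
\]

On the other hand, $V\otimes H^0(A(1))\to H^0(A(2))$ is surjective by (T3). So $A(2)\to G(2)$ factors through $J$. Thus $A(1)\to G(1)$ factors through $J(-1)$, and \eqref{eq:expand} gives $\theta(J')\leq\nu\theta(J)$. We conclude that $\theta(J)=0$. Finally, $A$ embeds in $H^0(J(-2))=H^0(J_1(-1))$, where $J_1=H^0(J(-1))\subset M_1$. Two applications of \eqref{eq:expand} give $\theta(A)=0$, a contradiction.
\end{proof}

\subsection{Cohomology of general restrictions}
For $0\leq k\leq p$, define
\[
\sh^i_k(E)=\inf\frac{h^{i+k}\bigl(E(-k)\otimes U_1\otimes\dots\otimes U_k\bigr)}{D_1\cdots D_k},
\]
where $U_j$ runs over $1$-complexes of all sizes $D_j$. Scalar matrices give $h^i$ of the restriction to a linear section of codimension $k$. By semicontinuity, general matrices of sufficiently divisible sizes approximate any finite set of these infima simultaneously. In particular $\sh^i_k$ is subadditive, and long exact sequences give
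\begin{equation}\label{eq:les}
\sh^1_k(E)\leq\sh^1_k(E(-1))+\sh^1_{k+1}(E),\qquad
\sh^0_{k+1}(E)\leq\sh^0_k(E)+\sh^1_k(E(-1)).
\end{equation}

\begin{corollary}\label{cor:h}
\begin{enumerate}[\rm(1)]
\item For every $j$ there is $C_j$ with $\sh^i_p(B(-j))\leq C_jm_*(B)$ for all $B$ and $i$.
\item Let $\bn\in(0,1)^p$ be rational and $E\in\cP_\bn(\leq\frac34)$. Then $\sh^1_k(E(-j))=0$ for $j\geq j_0$ and all $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $\nu<1$, adding zero rows turns a $\nu$-complex $U$ into the $1$-complex $U\oplus\cO(1)^{(1-\nu)D}[-1]$.

(1) Proposition~\ref{prop:restriction}(2), applied to the HN factors of $G$, gives $U$ with $m_\tau(G\otimes U)\leq2Dm_{\tau_\nu}(G)$. After $p$ steps we find $\nu_j$-complexes with
\[
m_\sigma(B\otimes U_1\otimes\dots\otimes U_p)\leq2^pD_1\cdots D_p\,m_\bn(B).
\]
By subadditivity, the zero rows add at most $C_BD_1\cdots D_p\sum(1-\nu_j)$ to the left side. Apply the mass-Hom bound for $\sigma$ and let $\nu_j\to1$.

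(2) By \eqref{eq:sandwich}, the summands coming from zero rows respect upper bounds on phases. So by induction on $k$, there are $1$-complexes for which the part of $E\otimes U_1\otimes\dots\otimes U_k$ of phase $>\frac34+2kw$ for $\sigma_{(\nu_{k+1},\dots,\nu_p)}$ has mass at most $\eta D_1\cdots D_k$, with $\eta$ arbitrarily small. For this stability condition, $\cO_X(j+k)[-k-1]$ has phases at least
\[
n-\tfrac1{10}-(p-k)-(k+1)=\tfrac9{10}.
\]
So it maps only to that small part, and the mass-Hom bound applies.
\end{proof}

\section{Comparison with tilt-stability}\label{sec:tilt}

We now identify the measure $\fm_*$. For threefolds, the stability conditions of \cite{LLL} are compared with the tilting construction in \cite{CF}.

Let $\Coh^\beta(X)$ be the tilt of $\Coh(X)$ at the slope $\beta$. We recall the following from \cite[Theorem 3.5 and Corollary 3.11]{BMS} and \cite[Proposition 2.12]{BLMS}. The pair $(-Z_*,\Coh^\beta(X))$ is a weak stability condition. The objects of the heart with $Z_*=0$ are the sheaves supported in codimension $\geq3$. Semistable objects satisfy $d^2\geq2re$, and hence $|r|+|d|+|e|\leq C|Z_*|$. Finally, $\cO_X[1]$ is semistable.

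Let $\cT$ be the associated slicing, normalized by $\cT((1,2])=\Coh^\beta(X)$. We call its HN factors \emph{tilt factors}. Then $\cO_X\in\cT(\phi_0)$ for some $\phi_0\in(0,1)$.

\begin{proposition}\label{prop:tilt}
For $\bn\in[0,1)^p$ and $0<\phi\leq1$, we have
\[
\cP_\bn(<\phi)\subset\cT(<\phi),\qquad\cT(\geq\phi)\subset\cP_\bn(\geq\phi).
\]
The measure $\fm_*(E)$ places the weight $|Z_*(A)|$ at the phase of each tilt factor $A$ of $E$.
\end{proposition}

\begin{proof}
\emph{Step 1: sheaves.} Let $G$ be a sheaf and let $S\subset X$ be a general linear surface section. Apply Proposition~\ref{prop:restriction}(1) to scalar matrices with some rows deleted, and let $\nu_j\to1$. This gives $\ell_{*,\phi}(G)\leq\ell_{\sigma,\phi}(G|_S(p)[-p])$. By (T2), $\fm_*(G)$ is supported in $[\operatorname{codim}G,2]$. In particular it vanishes in codimension $\geq3$.

\emph{Step 2: slopes.} Let $Q\in\cP_\bn(<1)$. By (T2), $Q$ lies in degrees $\geq0$ and $\mathcal H^0Q$ is torsion-free. By monotonicity, $\fm_*(Q)$ is supported in $(-\infty,\phi_\bn^+(Q)]$. For a nonzero $G\subset\mathcal H^0Q$, Step 1 and the triangle $(Q/G)[-1]\to G\to Q$ show that $\fm_*(G)$ is supported in $[0,1]$. So $\Im Z_*(G)\geq0$, that is, $\mu(G)\leq\beta$. The same argument applies after decreasing $b$ slightly, so $\mu(G)<\beta$. Consequently, sheaves with $\mu_{\min}\geq\beta$ have no maps to such $Q$. They lie in $\cP_\bn(\geq1)$, and their measures $\fm_*$ are supported in $[1,2]$.

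This argument also applies to $\sigma^\vee+n$. By \eqref{eq:dual}, its limit measure on $F^\vee(-p)$ is the reflection of $\fm_*(F)$ in the point $1$. Let $F$ be torsion-free with $\mu_{\max}(F)\leq\beta$. Then the previous paragraph applies to $\mathcal H^0(F^\vee(-p))$, while $\mathcal H^i(F^\vee)$ has codimension $>i$ for $i>0$. So $\fm_*(F)$ is supported in $[0,1]$. Altogether, $\fm_*$ is supported in $[0,1]$ on all of $\cT((0,1])$.

\emph{Step 3: tilt phases.} Let $Q\in\cP_\bn(<\phi)$. By Step 2, $Q\in\cT(\leq1)$. Suppose that its first tilt factor $P$ has phase $\geq\phi$. The triangle $(Q/P)[-1]\to P\to Q$ shows that $\fm_*(P)$ is supported in $[0,\phi)$. Hence $Z_*(P)=0$, and $P[1]$ is a sheaf of codimension $\geq3$. Then $\Hom(P,Q)=0$ by (T2), which is absurd. This proves the first inclusion, and the second follows by taking orthogonals.

For $A\in\cT(\phi)$, the measure $\fm_*(A)$ is now supported in $[\phi,1]$. Since $Z_*(A)\in\RR_{\geq0}e^{i\pi\phi}$, it is concentrated at $\phi$. For general $E$ and $\psi\in\RR$, subadditivity then shows that $\ell_{*,\psi}$ takes the same value on $E$ and on its zeroth cohomology in $\cT((\psi,\psi+1])$. This determines $\fm_*(E)$.
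\end{proof}

Put $v_u=(1,u,u^2/2)$ in the coordinates $(r,d,e)$. For $0<\phi<1$ we have
\[
\theta_{*,\phi}(v_u)=\tfrac12\sin(\pi\phi)(u-s)(t-u),
\]
where $s<\beta<t$ and $t-s\geq2\alpha>1$. The root $s=s(\phi)$ is increasing, and $s(\phi_0)=0$.

\begin{lemma}\label{lem:chord}
An object $A\in\cT(\phi)$ has class $xv_s-yv_t$ with $x,y\geq0$, and $\mu_{\max}(\mathcal H^0A)\leq s$.
\end{lemma}

\begin{proof}
The first claim follows from $d^2-2re=xy(t-s)^2\geq0$ and $\beta r-d=x(\beta-s)+y(t-\beta)\geq0$. The maximal destabilizing subsheaf of $\mathcal H^0A$ is a subobject of $A$ in $\cT((0,1])$. By the first claim, each of its tilt factors satisfies $d\leq s'r$ for some $s'\leq s$, as well as $d\leq\beta r$. So each satisfies $d\leq sr$, whatever the sign of $r$.
\end{proof}

By Propositions~\ref{prop:start} and \ref{prop:tilt}, all $\sigma_\bn$-phases of $\cO_X$ lie in $[\phi_0,\frac12]$ when $\bn\in[0,1)^p$. Let $m_*(E;\phi,\eta)$ be the weight of $\fm_*(E)$ outside $[\phi-\eta,\phi+\eta]$.

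\begin{lemma}\label{lem:spread}
For small $\eta>0$ there is $C_\eta$ such that, for all $E$ and all $\phi\in[\phi_0,\frac12]$,
\[
m_*(E;\phi,\eta)\leq C_\eta\bigl(R_{*,\phi}(E)+\ell^{\ZZ\setminus0}_{*,\phi}(E(1))\bigr).
\]
\end{lemma}

\begin{proof}
The first term bounds the weight at distance $>\eta$ from $\phi+\ZZ$. Let $E_i$ be the part of $E$ with tilt phases within $\eta$ of $\phi+i$. Passing to the limit in Proposition~\ref{prop:start}(1), we see that $\fm_*(A(1))$ is supported in $[\psi,\psi+w]$ for $A\in\cT(\psi)$. Subadditivity therefore gives
\[
\ell_{*,\phi+i}(E(1))\geq\ell_{*,\phi+i}(E_i(1))\geq\theta_{*,\phi+i}(E_i(1)).
\]
Since $\theta_{*,\phi}(v_{s+1})>0>\theta_{*,\phi}(v_{t+1})$, Lemma~\ref{lem:chord} shows that the right side is at least $c\,m_*(E_i)$ for small $\eta$.
\end{proof}

\section{Almost flat sheaves}\label{sec:flat}

Simple connectivity enters in this section, where we produce sections of objects which are numerically close to a trivial bundle. For a torsion-free sheaf $F$ with slope HN factors $F_i$, put
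\[
\partial(F)=\sum_ir(F_i)\mu(F_i)^2-e(F).
\]
This is nonnegative by the Bogomolov inequality.

\subsection{Surfaces}
Let $S\subset X$ be a smooth linear surface section, with the Fubini--Study metric. It is simply connected by the Lefschetz theorem. The constants below do not depend on the rank.

\begin{lemma}\label{lem:frame}
Let $F$ be a Hermitian bundle of rank $k$ on $S$, with a unitary connection of curvature $\Theta$. There is a smooth map $u\colon S\times\CC^k\to F$ of pointwise operator norm at most $1$ such that, in Hilbert--Schmidt norms,
\[
\int_S\bigl(k-|u|^2+|\nabla u|^2\bigr)\leq C\int_S|\Theta|^2.
\]
\end{lemma}

\begin{proof}
Cover $S$ by finitely many small convex balls $B_a$, with a partition of unity $\chi_a$. Over each $\overline B_a$ choose a smooth family of paths from a base point to $x\in\overline B_a$. As $\pi_1(S)=1$, two of these families are smoothly homotopic over $\overline B_a\cap\overline B_b$, with fixed end points. Let $u_a$ be the parallel transport of a unitary frame at the base point, and put $u=\sum\chi_au_a$. Then
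\[
k-|u|^2=\tfrac12\sum_{a,b}\chi_a\chi_b|u_a-u_b|^2,\qquad
\nabla u=\sum_a\bigl(\chi_a\nabla u_a+d\chi_a\otimes(u_a-u_b)\bigr)\ \text{ on }B_b.
\]
By the variation formula for parallel transport, $|\nabla u_a|$ and $|u_a-u_b|$ are bounded by integrals of $|\Theta|$ over the paths and the homotopies. So the left side in the lemma is at most $\int|\Theta|^2d\lambda$, for a finite measure $\lambda$ independent of $F$.

Composing flows of finitely many vector fields which span the tangent bundle, we obtain a compact family of diffeomorphisms $g$, with a probability measure for which $g(x)$ has uniformly bounded density. Moving all our choices by $g$ gives the bound $C\int|\Theta|^2d(g_*\lambda)$. Its average over $g$ is at most $C\int_S|\Theta|^2$, so some $g$ does what is required.
\end{proof}

\begin{proposition}\label{prop:surface}
Let $F$ be a torsion-free sheaf on $S$, and put $\varepsilon(F)=\partial(F)+\sqrt{\rk(F)\partial(F)}$. Then, for $j\geq0$,
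\[
h^1(F(-j))\leq C_j\varepsilon(F),\qquad h^0(F)-h^1(F)\geq\rk F-C\varepsilon(F).
\]
The constants are locally uniform in $S$ for the classical topology.
\end{proposition}

\begin{proof}
By the Cauchy--Schwarz inequality we may assume that $F$ is slope stable. The length of $F^{**}/F$ is $\partial(F)-\partial(F^{**})$, so we may also assume that $F$ is locally free. By \cite{Don}, it has a Hermite--Einstein metric. The Chern--Weil formula gives $\int|\Theta|^2=8\pi^2\partial(F)$. Put $k=\rk F$. For a fixed Hermitian line bundle $M$, we claim that
\begin{equation}\label{eq:h0}
h^0(F\otimes M)\leq k\,h^0(M)+C\partial(F).
\end{equation}

The Bochner formula and the mean value inequality give $\sup|s|^2\leq C(1+\mu^2)\|s\|_{L^2}^2$ for holomorphic sections $s$ of $F\otimes M$, where $\mu=\mu(F)$. So an orthonormal basis $s_i$ satisfies $\sum s_is_i^*\leq C(1+\mu^2)\,\mathrm{id}$ pointwise. If $|\mu|\geq1$, taking the trace and integrating proves \eqref{eq:h0}, since $k\mu^2\leq2\partial(F)$. If $|\mu|\leq1$, then Lemma~\ref{lem:frame} gives
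\[
\sum\|u^*s_i\|^2\geq h^0(F\otimes M)-C\partial(F),\qquad\sum\|\bar\partial(u^*s_i)\|^2\leq C\partial(F).
\]
Let $\Pi$ be the orthogonal projection onto $H^0(M)^k$. The spectral gap of $\bar\partial$ on $M$ gives $\|f\|^2\leq\|\Pi f\|^2+C\|\bar\partial f\|^2$ for sections $f$ of $M^k$. As $\Pi u^*$ is a contraction, $\sum\|\Pi u^*s_i\|^2\leq k\,h^0(M)$. This proves \eqref{eq:h0}.

By Serre duality, \eqref{eq:h0} also holds with $h^2$ in place of $h^0$. Riemann--Roch and the curvature bound give $|\chi(F\otimes M)-k\chi(M)|\leq C\varepsilon(F)$. Both inequalities follow, because $h^1(\cO_S(-j))=0$ for $j\geq0$. The line bundles used are $\cO_S(-j)$ and $\omega_S(j)$. Their $h^0$ does not depend on $S$, so their spectral gaps are locally uniform, as are the other constants.
\end{proof}

\subsection{Lifting sections}

\begin{proposition}\label{prop:sections}
There is $\eta_0>0$ with the following property. Let $\bn\in(0,1)^p$ be rational, and let $E\in\cP_\bn(\leq\frac34)$ satisfy
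\[
m_*(E;\phi_0,\eta_0)\leq\eta_0m_*(E),\qquad -e(E)\leq\eta_0m_*(E).
\]
Then $h^0(E)\geq\eta_0m_*(E)$.
\end{proposition}

\begin{proof}
All constants are independent of $E$, of $\bn$, and of the small number $\eta_0$.

Let $A$ be a tilt factor with phase within $\eta_0$ of $\phi_0$, and write its class as in Lemma~\ref{lem:chord}. Then $|s|\leq C\eta_0$, the mass of $A$ is comparable to $x+y$, and $-2e(A)=yt^2-xs^2$. Summing over these factors, the hypotheses give $\sum y\leq C\eta_0m_*(E)$.

Let $F\subset\mathcal H^0A$ be the part of the slope HN filtration with slopes $\geq s-1$. Let $B=A/F$, a quotient in $\cT((0,1])$. The form $sr-d$ is nonnegative on every slope HN factor of $\mathcal H^0A$ and on $\mathcal H^1A[-1]$. Its value on $A$ is $y(t-s)$. Therefore
\[
|r(B)|+|d(B)|\leq Cy,\qquad\sum r(F_i)\mu(F_i)^2\leq C(y+\eta_0x),
\]
where the $F_i$ are the factors of $F$. The Bogomolov inequality for the $F_i$ now gives $-e(B)=e(F)-e(A)\leq C(y+\eta_0x)$. The tilt phases of $B$ lie in $[\phi_0/2,1]$, so
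\[
m_*(B)\leq C\bigl(C\Im Z_*(B)-\Re Z_*(B)\bigr)\leq C(y+\eta_0x).
\]
This bounds $|e(B)|$, and hence $\partial(F)$, in the same way. Thus $E$ is an iterated extension of torsion-free sheaves $F$ and of objects $B$, among which we count the remaining tilt factors, such that
\[
\sum\partial(F)+\sum m_*(B)\leq C\eta_0m_*(E),\qquad\sum\rk F\geq c\,m_*(E).
\]

For a semistable sheaf $G$ and a general hyperplane section $Y$, Langer's theorem \cite[Theorem 3.1]{Lan} states that the HN factors $G_i$ of $G|_Y$ satisfy
\[
\sum r(G_i)\bigl(\mu(G_i)-\mu(G)\bigr)^2\leq r(G)\mu(G)^2-2e(G).
\]
By convexity it follows that $\partial(F|_S)\leq3^p\partial(F)$ for a general $S$. We may choose $S$ in a fixed small open set of the parameter space. Proposition~\ref{prop:surface} and Corollary~\ref{cor:h}(1) then give
\[
\sh^1_p(E(-j))\leq C\sqrt{\eta_0}\,m_*(E)\qquad(1\leq j\leq j_0).
\]
In an iterated extension, $h^0$ is at least the sum of $h^0-h^1-h^{-1}$ over the factors. Also, $h^1-h^0$ is upper semicontinuous for complexes without negative cohomology. Hence
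\[
\sh^0_p(E)\geq\sum_F(h^0-h^1)(F|_S)-C\sum_Bm_*(B)\geq(c-C\sqrt{\eta_0})\,m_*(E).
\]

By Corollary~\ref{cor:h}(2), the first inequality in \eqref{eq:les} and descending induction on $k$, we get $\sh^1_k(E(-j))\leq C\sqrt{\eta_0}\,m_*(E)$ for all $k$ and all $j\geq1$. The second inequality in \eqref{eq:les} now gives $h^0(E)=\sh^0_0(E)\geq(c-C\sqrt{\eta_0})\,m_*(E)$.
\end{proof}

\section{Isolating the structure sheaf}\label{sec:isolation}

We now choose $\bn$ and construct the linear form $\rho$. Let $K\geq2$ be an integer and let $\epsilon>0$ be small. Put
\[
\nu_j=1-K^j\epsilon,\qquad\bn=(\nu_1,\dots,\nu_p),\qquad\Xi=\prod_{j=1}^p\{\nu_j,\nu_{j+1}\}.
\]
In this section $Z$, $\cP$ and $m$ refer to $\sigma_\bn$. Define a linear form by
\[
f_\phi(E)=\Re\bigl(e^{-i\pi\phi}Z(E)\bigr)+\sum_{\bn'\in\Xi}\bigl(\theta_{\bn',\phi}(E)+\theta_{\bn',\phi}(E(1))\bigr).
\]
A sequence of nonzero objects $E\in\cP([-1,\frac34])$ is \emph{concentrated at $\phi$} if $\fm_\bn(E)/m(E)$ tends to the Dirac measure at $\phi$. We omit the index of the sequence, along which $\bn$ is fixed.

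\begin{lemma}\label{lem:box}
For a sequence concentrated at $\phi\in[\phi_0,\frac12]$ and small $\eta>0$, we have
\[
f_\phi(E)\geq(1-o(1))\,m(E),\qquad m_*(E;\phi,\eta)\leq\frac{C_\eta}Kf_\phi(E)+o(m(E)),
\]
where $C_\eta$ is independent of $K$ and $\epsilon$.
\end{lemma}

\begin{proof}
For $\bn'\in\Xi$, monotonicity and symmetry give $\sigma_\bn\leq\sigma_{\bn'}\leq\sigma_{(\nu_2,\dots,\nu_p)}$. By \eqref{eq:sandwich},
\[
\sigma_\bn\leq\sigma_{\bn'}\leq T\sigma_{\bn'}\leq\sigma_\bn+1.
\]
Suppose first that $E\in\cP(\phi)$. Then $R_{\bn',\phi}=\theta_{\bn',\phi}$ on both $E$ and $E(1)$. Moreover $R_{\bn,\phi}(E)$ and $\ell^{\ZZ\setminus0}_{\bn,\phi}(E(1))$ vanish. By subadditivity and continuity in $\phi$, these equalities hold up to $o(m(E))$ for a concentrated sequence. This gives the first claim.

Applying Lemma~\ref{lem:convex} in each variable, with $\lambda\leq1/(K-1)$, we obtain
\[
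\ell^I_{*,\phi}\leq2^p\ell^I_{\bn,\phi}+\frac CK\sum_{\bn'\in\Xi}R_{\bn',\phi}.
\]
The second claim follows from Lemma~\ref{lem:spread}.
\end{proof}

\begin{proposition}\label{prop:stable}
For every large $K$, there are arbitrarily small rational $\epsilon$ for which $\cO_X$ is $\sigma_\bn$-stable.
\end{proposition}

\begin{proof}
The semistable subobjects of $\cO_X$ in $\cT((0,1])$ with phase $\geq\phi_0/2$ have finitely many classes $(r,d,e)$. Those of phase $\phi_0$ have positive rank, by Lemma~\ref{lem:chord} applied to them and to their quotients. Fix a small $\eta$ such that all those of phase $\geq\phi_0-\eta$ have positive rank.

Suppose that $\cO_X$ is not $\sigma_\bn$-stable. Let $P$ be a stable subobject of its first HN factor, of phase $\phi\in[\phi_0,\frac12]$, and let $Q$ be the cone of $P\to\cO_X$. The map $\cO_X\to Q$ is nonzero, so by (T2) it is injective on $\mathcal H^0$. Hence $\mathcal H^0P=0$. Both $P$ and $Q$ lie in $\cT(<1)$. So if the first tilt factor of $P$ has positive phase, it is a subobject of $\cO_X$ with vanishing $\mathcal H^0$. We conclude that
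\begin{equation}\label{eq:low}
m_*(P;\phi,\eta)=m_*(P).
\end{equation}

Next, with constants independent of $K$ and $\epsilon$, we have
\begin{equation}\label{eq:cost}
c\,m(P)\leq\theta_{\bn,\phi}(P(1))\leq C\,m(P).
\end{equation}
The upper bound is (T4). For the lower bound, note that the complex conjugate of $Z$ is $q(T)Z$, where $q$ is a fixed polynomial with $q(1)=1$ and $q(e^H)=e^{2iaH}$. If the bound failed along a sequence, Lemma~\ref{lem:avoid} would give $e^{-2\pi i\phi}\to1$, which is impossible.

Let $v$ be the derivative of the phase of $P$ with respect to $\log\epsilon$. Then $\pi v\,m(P)=\sum_jK^j\epsilon g_j$, where $g_j=-\partial_{\nu_j}\theta_{\bn,\phi}(P)\geq0$. For $\bn'\in\Xi$ or $\bn'=(1,\dots,1)$, partial fractions give
\[
\prod_j(1-\nu_j'T)=\prod_j(1-\nu_jT)+\sum_jc_jT\prod_{i\neq j}(1-\nu_iT),\qquad c_j=O_K(\epsilon).
\]
Using also $\nu_jT^2=T-T(1-\nu_jT)$, we deduce
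\[
\theta_{\bn',\phi}(P)=O_K(v)\,m(P),\qquad\theta_{\bn',\phi}(P(1))=\theta_{\bn,\phi}(P(1))+O_K(v+\epsilon)\,m(P).
\]
If $v$ and $\epsilon$ are small in terms of $K$, then \eqref{eq:cost} gives $f_\phi(P)\leq Cm(P)$ and $m_*(P)\geq c\,m(P)$, with constants independent of $K$. For large $K$ this contradicts \eqref{eq:low} and Lemma~\ref{lem:box}.

Hence $v\geq c_K>0$ whenever $\epsilon$ is small and $\cO_X$ is not stable. By \eqref{eq:support}, the right Dini derivatives of $\phi^+(\cO_X)$ with respect to $\log\epsilon$ are then at least $c_K$. As $\phi^+(\cO_X)$ is bounded, this cannot hold for all small $\epsilon$. Stability is open, so $\epsilon$ can be taken rational.
\end{proof}

\begin{proposition}\label{prop:isolation}
There is a rational $\bn\in(0,1)^p$ such that $\cO_X$ is $\sigma_\bn$-stable, of phase $\phi_1$ say, and there is a real linear form $\rho$ on $\Knum(X)$ with $\rho(\cO_X)=0$ such that
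\[
\rho(E)\geq c\,m(E)
\]
for all stable $E\not\cong\cO_X$ with phase sufficiently close to $\phi_1$.
\end{proposition}

\begin{proof}
Choose $K$ large, and then $\epsilon$ small as in Proposition~\ref{prop:stable}. We may assume that $|\phi_1-\phi_0|\leq\eta_0/2$. Put $f=f_{\phi_1}$ and $\theta=\theta_{\bn,\phi_1}$. As $\epsilon\to0$, the number $f(\cO_X)$ tends to a limit independent of $K$. Define
\[
\rho=-e+K^{-1/2}f-\kappa\Re(e^{-i\pi\phi_0}Z_*),
\]
where $\kappa$ is determined by $\rho(\cO_X)=0$. Then $\kappa=O(K^{-1/2})$, so we may assume $0<\kappa\leq\eta_0\leq1$.

\emph{Step 1. Every sequence concentrated at $\phi_1$ eventually satisfies}
\begin{equation}\label{eq:star}
\rho(E)+Ch^0(E)\geq c\,m(E).
\end{equation}
Let $|e|\leq C_0m_*$. If $K^{-1/2}f(E)\geq2(C_0+1)m_*(E)$, then $\rho(E)\geq\frac12K^{-1/2}f(E)$. Otherwise, as $K$ is large, Lemma~\ref{lem:box} gives $m_*(E;\phi_0,\eta_0)\leq\eta_0m_*(E)$. By Proposition~\ref{prop:sections}, either $-e(E)$ or $h^0(E)$ is then at least $\eta_0m_*(E)$. In both cases $\rho(E)+Ch^0(E)\geq K^{-1/2}f(E)$. Since eventually $f(E)\geq\frac12m(E)$, this proves \eqref{eq:star}.

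\emph{Step 2. Semistable objects $E$ with phases tending to $\phi_1$ satisfy $\rho(E)\geq-o(m(E))$.}
Choose positive numbers $t\to0$ with $\phi(E)-\phi_1=o(t)$. Deform $\sigma_\bn$ by adding $ite^{i\pi\phi_1}\rho$ to $Z$. This replaces $\theta$ by $\theta+t\rho$, and $\cO_X$ stays stable of phase $\phi_1$. Let $E\to Q$ be the part of $E$ of phase $<\phi_1$ for the deformed stability condition. Then $h^0(Q)=0$, so eventually $\rho(Q)\geq0$ by \eqref{eq:star}. Moreover $Q\in\cP([\phi(E),\phi_1+o(1)])$ and $m(Q)=O(m(E))$. Hence
\[
(\theta+t\rho)(E)\geq(\theta+t\rho)(Q)\geq\theta(Q)\geq-o(t)\,m(E).
\]
As $\theta(E)=o(t)\,m(E)$, the claim follows.

\emph{Step 3.} Let $E\not\cong\cO_X$ run through a sequence of stable objects with phases tending to $\phi_1$. We must show that $\liminf\rho(E)/m(E)>0$. By \eqref{eq:star} we may assume that $k=h^0(E)>0$, so that $\phi(E)>\phi_1$.

Let $B$ be the cone of the evaluation map $\cO_X^k\to E$. As $H^1(\cO_X)=0$, we have $H^{\leq0}(X,B)=0$. The mass-Hom bound gives $m(B)\leq Cm(E)$. Conversely, $\Hom(E,\cO_X)=0$ implies $k\leq\dim\Hom(B,\cO_X[1])\leq Cm(B)$, by Serre duality and the mass-Hom bound. So $m(E)\leq Cm(B)$.

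We have $B\in\cP([\phi_1,\phi_1+1])$ and $\theta(B)=o(m(E))$. Truncate $B$ at the phase $\phi_1+\frac14$ to get a triangle $B''[1]\to B\to B'$. Each of $B'$ and $B''$ is concentrated at $\phi_1$ along any subsequence on which its mass is comparable to $m(E)$.

Let $I$ be the cone of $B''\to\cO_X^k$. It is also the fiber of $E\to B'$, so $I\in\cP([\phi_1,\phi(E)])$. By Step 2, $\rho(B'')=-\rho(I)\leq o(m(E))$. Since $h^0(B'')=0$, inequality \eqref{eq:star} forces $m(B'')=o(m(E))$. The mass-Hom bound then gives $h^0(B')=o(m(E))$. Applying \eqref{eq:star} to $B'$, we get
\[
\rho(E)=\rho(B')-\rho(B'')\geq c\,m(B)-o(m(E)),
\]
as required.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to replace the real part of the central charge by $-\rho$.

\begin{proof}[Proof of Theorem~\ref{thm:conifold}]
Rescale and rotate $\sigma_\bn$ from Proposition~\ref{prop:isolation} to obtain $\tau_1=(Z_1,\cA)$, with $\cO_X\in\cA$ and $Z_1(\cO_X)=-1$. It is geometric by (T1). Write $Z_1=-\rho_1+i\theta$, and put
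\[
\rho_t=(1-t)\rho+t\rho_1,\qquad Z_t=-\rho_t+i\theta.
\]
As $Z_1$ takes values in $\QQ(i)$, the category $\cA$ is noetherian \cite[Proposition 5.0.1]{AP}. The object $\cO_X$ is simple in $\cA$ and has no self-extensions, so its direct sums form a Serre subcategory. The quotient $\overline\cA$ is the heart of a bounded t-structure on $\Db(X)/\langle\cO_X\rangle$ \cite[Proposition 2.20]{AGH}.

By Proposition~\ref{prop:isolation}, $Z_t$ is a stability function on $\cA$ for $t>0$, and $Z_0$ is one on $\overline\cA$. Both categories are noetherian and $\theta$ is discrete, so HN filtrations exist \cite[Proposition 4.10]{MS}.

Let $E\in\cA$ satisfy $\Hom(\cO_X,E)=0$ and be $Z_t$-semistable, where for $t=0$ this refers to its image in $\overline\cA$. We claim that, uniformly in $t\in[0,1]$,
\begin{equation}\label{eq:final}
m_{\tau_1}(E)\leq C|Z_t(E)|.
\end{equation}
By Proposition~\ref{prop:isolation}, every $\tau_1$-stable $A\in\cA$ other than $\cO_X$ satisfies
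\[
\pm\rho_t(A)+C\theta(A)\geq c\,m_{\tau_1}(A),
\]
with the sign $+$ if its phase exceeds $\frac12$, and $-$ otherwise. Let $0\to E^+\to E\to E^-\to0$ be the truncation of $E$ at the $\tau_1$-phase $\frac12$. By semistability, $\rho_t(E^+)\leq0$ if $\rho_t(E)\leq0$, and $\rho_t(E^-)\geq0$ otherwise. In both cases $\rho_t(E^+)$ and $-\rho_t(E^-)$ are at most $|\rho_t(E)|$. So the $\tau_1$-stable factors $A_i\not\cong\cO_X$ of $E$ have total mass at most $C|Z_t(E)|$.

The factors isomorphic to $\cO_X$ lie in the part of $E$ of phase $1$, which has no sections. On objects of phase $1$, the function $h^0-h^1$ is superadditive. So the number of these factors is at most $\sum h^1(A_i)$, and the mass-Hom bound proves \eqref{eq:final}.

Together with the support property of $\tau_1$, inequality \eqref{eq:final} gives (2). It also gives (3), since every object of $\overline\cA$ lifts to an object of $\cA$ without sections. In particular, $\tau_t=(Z_t,\cA)$ has full support for $t>0$, and (1) is clear. Finally, two stability conditions with the same central charge agree if the heart of one lies in $\cP((-1,2])$ for the other \cite[Section 2.2]{LMPSZ}. So $\tau_{t'}$ is the small deformation of $\tau_t$ for $t'$ near $t$. Thus the path is continuous and lies in $\Stab^\dagger(X)$.
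\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As $\cO_X$ is exceptional, both $\cO_X^\perp$ and ${}^\perp\cO_X$ are equivalent to $\Db(X)/\langle\cO_X\rangle$, and $\Knum(\cO_X^\perp)=\Knum(X)/\ZZ[\cO_X]$. So Theorem~\ref{thm:conifold}(3) gives a stability condition with full support on $\cO_X^\perp$.

Let $G\in{}^\perp\cO_X$. Morphisms from $G$ are the same in $\Db(X)$ and in the quotient. For $E$ as in \eqref{eq:final} with $t=0$, and any $i$, we obtain
\[
\dim\Hom(G,E[i])\leq C_G\,m_{\tau_1}(E)\leq CC_G|Z_0(E)|.
\]
Summing over HN factors gives the mass-Hom bound, which then holds on the whole connected component. The category $\cO_X^\perp$ is smooth and proper, so \cite[Theorem 2.35]{HLR} yields the proper good moduli spaces.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} Abramovich, D., Polishchuk, A., Sheaves of t-structures and valuative criteria for stable complexes, {\it J. Reine Angew. Math.} {\bf 590} (2006), 89--130.

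\bibitem{AGH} Antieau, B., Gepner, D., Heller, J., K-theoretic obstructions to bounded t-structures, {\it Invent. Math.} {\bf 216} (2019), 241--300.

\bibitem{ATL} Aravena, A., Liu, P., Tevelev, J., Gepner stability conditions on hypersurface categories, eprint {\tt arXiv:2611.05350}.

\bibitem{Bay19} Bayer, A., A short proof of the deformation property of Bridgeland stability conditions, {\it Math. Ann.} {\bf 375} (2019), 1597--1613.

\bibitem{BLMS} Bayer, A., Lahoz, M., Macr\`i, E., Stellari, P., Stability conditions on Kuznetsov components, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 56} (2023), 517--570.

\bibitem{BMS} Bayer, A., Macr\`i, E., Stellari, P., The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds, {\it Invent. Math.} {\bf 206} (2016), 869--933.

\bibitem{Bol} Bolognese, B., A local compactification of the Bridgeland stability manifold, {\it Adv. Geom.} {\bf 23} (2023).

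\bibitem{Bri07} Bridgeland, T., Stability conditions on triangulated categories, {\it Ann. of Math. (2)} {\bf 166} (2007), 317--345.

\bibitem{Bri08} Bridgeland, T., Stability conditions on K3 surfaces, {\it Duke Math. J.} {\bf 141} (2008), 241--291.

\bibitem{BPPW} Broomhead, N., Pauksztello, D., Ploog, D., Woolf, J., Partial compactification of stability manifolds via massless semistable objects, eprint {\tt arXiv:2208.03173}.

\bibitem{Cheng} Cheng, Y., A remark on the full support property, eprint {\tt arXiv:2608.14540}.

\bibitem{CF} Cheng, Y., Feyzbakhsh, S., Stability conditions on threefolds, eprint {\tt arXiv:2607.04788}.

\bibitem{Chou} Chou, T.-Y., Stability manifolds and resolutions of singularities, eprint {\tt arXiv:2611.21297}.

\bibitem{CB} Crawley-Boevey, W., On homomorphisms from a fixed representation to a general representation of a quiver, {\it Trans. Amer. Math. Soc.} {\bf 348} (1996), 1909--1919.

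\bibitem{Don} Donaldson, S., Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles, {\it Proc. London Math. Soc.} {\bf 50} (1985), 1--26.

\bibitem{FR} Fortin, M., Reutenauer, C., Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank, {\it S\'em. Lothar. Combin.} {\bf 52} (2004), Art. B52f.

\bibitem{HLR} Halpern-Leistner, D., Robotis, A., The space of augmented stability conditions, eprint {\tt arXiv:2501.00710}.

\bibitem{HLR2} Halpern-Leistner, D., Robotis, A., Properties of deformed mass and phase functions, eprint {\tt arXiv:2606.00396}.

\bibitem{IQS} Ivanyos, G., Qiao, Y., Subrahmanyam, K. V., Non-commutative Edmonds' problem and matrix semi-invariants, {\it Comput. Complexity} {\bf 26} (2017), 717--763.

\bibitem{Krah} Krah, J., A phantom on a rational surface, {\it Invent. Math.} {\bf 235} (2024), 1009--1018.

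\bibitem{KLP} Kuznetsov, A., Liu, S., Perry, A., Inducing t-structures on semiorthogonal components, eprint {\tt arXiv:2606.26193}.

\bibitem{Lan} Langer, A., Semistable sheaves in positive characteristic, {\it Ann. of Math. (2)} {\bf 159} (2004), 251--276.

\bibitem{Li25} Li, C., A real reduction of the manifold of Bridgeland stability conditions, eprint {\tt arXiv:2506.21995}.

\bibitem{Li26} Li, C., A remark on stability conditions on smooth projective varieties, eprint {\tt arXiv:2601.22994}.

\bibitem{LLL} Li, C., Liu, Zh., Liu, Zi., Macr\`i, E., Perry, A., Stellari, P., Zhao, X., Stability conditions and moduli spaces on projective families, eprint {\tt arXiv:2607.28411}.

\bibitem{LMPSZ} Li, C., Macr\`i, E., Perry, A., Stellari, P., Zhao, X., Stability conditions on products of curves and Hilbert schemes of surfaces, eprint {\tt arXiv:2512.14207}.

\bibitem{MS} Macr\`i, E., Schmidt, B., Lectures on Bridgeland stability, in {\it Moduli of curves}, 139--211, Lect. Notes Unione Mat. Ital. {\bf 21}, Springer, 2017.

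\bibitem{PPZ} Perry, A., Pertusi, L., Zhao, X., Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties, {\it Geom. Topol.} {\bf 26} (2022), 3055--3121.

\end{thebibliography}
\end{document}
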